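\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{{\rm trop}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}
\sloppy

\title[Algebraicity of dynamical degrees]{Algebraicity of dynamical degrees\\ on positive spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bellon and Viallet conjectured that the entropy of a rational map is the logarithm of an algebraic integer. This is false for general birational maps. We prove it for automorphisms of positive spaces with enough global functions, and for all automorphisms of smooth affine log Calabi--Yau varieties containing a torus, in every dimension. We also prove it for the $Y$-transformation of every mutation loop of every skew-symmetrizable matrix, and we show that this entropy is computed by finitely many linear eigenvalue problems. The proofs compare Newton polytopes in different charts by means of tropical points. As applications, we prove the conjecture of Galashin and Pylyavskyy that a bipartite recurrent quiver with a weakly subadditive labeling has zero entropy, and we determine the entropy of every cluster recurrence of period one, as conjectured by Fordy and Hone.
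\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Algebraic entropy and cluster algebras}
Let $f$ be a dominant rational self-map of $\mathbb P^n$. Its (first) {\em dynamical degree} is
\[
\lambda(f)\coloneqq\lim_{m\to\infty}(\deg f^m)^{1/m},
\]
and $\log\lambda(f)$ is its {\em algebraic entropy}. Bellon and Viallet \cite{BV} proposed the entropy as a test of integrability and conjectured that $\lambda(f)$ is always an algebraic integer. The conjecture holds for birational maps of surfaces \cite{DiF} and for endomorphisms of affine surfaces \cite{FJ,Abb}. It fails for rational maps of $\mathbb P^2$ \cite{BDJ} and for birational maps of $\mathbb P^n$ with $n\geq 3$ \cite{BDJK}.

It is therefore natural to ask whether the conjecture holds for automorphisms of affine varieties of higher dimension. Dang and Favre \cite{DaF} proved that $\lambda(f)$ is algebraic for proper polynomial maps of affine space whose second dynamical degree is smaller than $\lambda(f)^2$, and for all automorphisms of $\C^3$.

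A second class of maps for which the question has been studied comes from cluster algebras \cite{FZ1}. A {\em mutation loop} of a skew-symmetrizable $n\times n$ integer matrix $B$ is a finite sequence of mutations and permutations of the indices which takes $B$ to itself. Applied to the coefficient-free seed $({\bf x},B)$ and to the $Y$-seed $({\bf y},B)$, it gives two birational maps $\varphi_A$ and $\varphi_Y$, called {\em cluster transformations}. Examples include the Somos-$4$ and Somos-$5$ recurrences, $T$-systems, and the actions of mapping classes on Teichm\"uller spaces of punctured surfaces.

The entropy of cluster transformations has been studied in three settings. Fordy and Hone \cite{FH} treated the loops with a single mutation, and classified those of zero entropy subject to conjectures on the growth of denominators. Galashin and Pylyavskyy \cite{GP} treated bipartite recurrent quivers. They proved that zero entropy forces the existence of a weakly subadditive labeling, and conjectured the converse. Ishibashi and Kano \cite{IK} treated {\em sign-stable} loops, for which the relevant tropical orbits eventually stay in one domain of linearity. For such loops they bounded both entropies in terms of the spectral radii of an integer matrix and its inverse. The bounds agree when the characteristic polynomial is palindromic up to sign, which they conjectured to be always the case. To our knowledge, algebraicity has not been established for arbitrary mutation loops.

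\subsection{Global functions and main results}
Our starting point is an observation of Cao \cite{Cao26}. On a positive space, the value of a tropical point on a subtraction-free global function is given, in every chart, by the support function of the Newton polytope. Cao deduced that global monomials are linearly independent. We apply the observation to the charts obtained by iterating one map.

Let ${\bf z}=(z_1,\ldots,z_n)$ be the coordinates of $(\C^*)^n$, and put $\omega=d\log z_1\wedge\cdots\wedge d\log z_n$. A rational function is {\em subtraction-free} if it is a quotient of two non-zero polynomials with coefficients in $\Z_{\geq0}$.

\begin{definition}\label{def:main}
Let $f$ be a birational self-map of $(\C^*)^n$.
\begin{itemize}
\item[(i)] We call $f$ {\em admissible} in either of the following cases:
\begin{itemize}
\item[(P)] the components of $f$ and of $f^{-1}$ are subtraction-free;
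\item[(V)] $f^*\omega$ is a constant multiple of $\omega$.
\end{itemize}
\item[(ii)] A {\em global function} for an admissible map $f$ is a non-zero rational function $u$ such that $u\circ f^m$ is a Laurent polynomial for all $m\in\Z$. In case (P) we also require $u$ to be subtraction-free.
\item[(iii)] We say that $f$ has {\em enough global functions} if there is a finite set of global functions which contains $n$ algebraically independent elements, and such that $0$ is an interior point of the convex hull of their Newton polytopes.
\end{itemize}
\end{definition}

Case (P) says that the charts ${\bf z}\circ f^m$, $m\in\Z$, form a positive space in the sense of \cite{FG,Cao26}. A {\em weak Perron unit} is a real algebraic unit $\lambda\geq1$ all of whose Galois conjugates have modulus at most $\lambda$.

\begin{theorem}[Theorem \ref{thm:general}]\label{intro-1}
Let $f$ be an admissible birational map of $(\C^*)^n$ with enough global functions. Then $\lambda(f)$ is a weak Perron unit of degree at most $\max_d\, d\binom nd$.
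\end{theorem}

No hypothesis is made on the other dynamical degrees of $f$, and $f$ is not assumed to be a composition of mutations.

\begin{corollary}[Corollary \ref{cor:CY}]\label{intro-CY}
Let $X$ be a smooth complex affine variety which contains $(\C^*)^n$ as a dense open subset, and on which $\omega$ extends to a regular form. Then the dynamical degree of every automorphism of $X$ is a weak Perron unit.
\end{corollary}

For cluster transformations we can remove the hypothesis on global functions and obtain an exact formula. Let $T:\R^n\to\R^n$ be the tropicalization of $\varphi_Y$. A number $\mu>0$ is a {\em tropical eigenvalue} of the loop if $T(q)=\mu q$ for some $q\neq0$. The lattice $\{\gamma\in\Z^n\mid B^T\gamma=0\}$ consists of the gradings of the cluster algebra. The loop acts on it by a linear automorphism $L$. We write $\rho$ for the spectral radius, with $\rho(L^{\pm1})=1$ if this lattice is zero.

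\begin{theorem}[Theorem \ref{thm:cluster}]\label{intro-2}
Consider any mutation loop of a skew-symmetrizable $n\times n$ matrix $B$, and put $\lambda=\lambda(\varphi_Y)$.
\begin{itemize}
\item[(i)] $\lambda$ is a weak Perron unit of degree at most $n$. It is the largest of the numbers $1$ and $\mu^{\pm1}$, where $\mu$ runs over the tropical eigenvalues.
\item[(ii)] $\lambda=\lambda(\varphi_Y^{-1})=\max\{\lambda(\varphi_A),\lambda(\varphi_A^{-1})\}$.
\item[(iii)] $\lambda(\varphi_A)=\lambda$ in each of the following cases: {\rm(a)} $B$ has a reddening sequence; {\rm(b)} $\rho(L)=\rho(L^{-1})$, which holds if $B$ has corank at most $2$; {\rm(c)} $\varphi_A$ is birationally conjugate to its inverse.
\end{itemize}
\end{theorem}

For a loop with $r$ mutations, part (i) reduces the computation of $\lambda$ to $2^r$ linear eigenvalue problems with sign conditions. The next two results concern the settings of \cite{GP} and \cite{FH}. The terminology is recalled in Section \ref{sec:applications}.

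\begin{corollary}[Corollary \ref{cor:GP}]\label{intro-GP}
The $T$-system of a bipartite recurrent quiver with a weakly subadditive labeling has zero entropy. In fact its degrees grow at most polynomially.
\end{corollary}

\begin{corollary}[Corollary \ref{cor:FH}]\label{intro-FH}
Let $a_1,\ldots,a_{n-1}$ be integers with $a_j=a_{n-j}$, and put $[a]_+=\max\{a,0\}$. The dynamical degree of the recurrence
\begin{equation}\label{eq:FM}
z_{m+n}z_m=\prod_{j=1}^{n-1}z_{m+j}^{[a_j]_+}+\prod_{j=1}^{n-1}z_{m+j}^{[-a_j]_+}
\end{equation}
is the largest modulus of a root of the polynomials $P_\pm(s)=s^n+1-\sum_j[\pm a_j]_+s^j$. It is also the growth rate of the exponents in the denominators of the $z_m$.
\end{corollary}

\begin{remark}
(i) For fixed $n$, only finitely many of the dynamical degrees in Theorems \ref{intro-1} and \ref{intro-2} (i) lie below a given bound, because their minimal polynomials have bounded degrees and coefficients. By Dimitrov's theorem \cite{Dim}, the entropy of $\varphi_Y$ is either zero or at least $(\log 2)/4n$.

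(ii) Three questions are left open. Outside the cases in Theorem \ref{intro-2} (iii), we obtain algebraicity only for the larger of $\lambda(\varphi_A)$ and $\lambda(\varphi_A^{-1})$. Our polynomial bound in Corollary \ref{intro-GP} is weaker than the quadratic growth predicted in \cite{GP}. We do not treat the intermediate dynamical degrees.

(iii) Several ideas besides that of \cite{Cao26} come from earlier work. Tropical $T$-systems are related to Newton polytopes in the work of Galashin and Pylyavskyy \cite{GP}. Polytopes which stay convex under piecewise linear changes of chart appear in \cite{ACGK,GHKK}. Theorem \ref{intro-2} relies on Cao's $F$-invariant \cite{Cao23}, which we use in the way that intersection numbers are used in Thurston's theory of surface diffeomorphisms \cite{Thu}. Tropical eigenvectors are analogues of the eigenvaluations of \cite{FJ}, and estimating degrees through $c$-vectors, $g$-vectors and $F$-polynomials follows \cite{IK}.
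\end{remark}

Section \ref{sec:general} contains the proof of Theorem \ref{intro-1}, and Section \ref{sec:cluster} that of Theorem \ref{intro-2}. The corollaries and some examples are in Section \ref{sec:applications}.

\section{Algebraicity of dynamical degrees via Newton polytopes}\label{sec:general}

We use the maximum norm on $\R^n$. For a positively homogeneous map $T$ we put $\|T\|=\max_{\|q\|\leq1}\|T(q)\|$. The letter $C$ denotes positive constants which do not depend on the number of iterations.

\subsection{Support functions and tropicalization}
For a non-zero Laurent polynomial $P=\sum c_{\bf h}{\bf z}^{\bf h}$, let
\[
P^\tr(q)=\max\{\langle{\bf h},q\rangle\mid c_{\bf h}\neq0\}
\]
be the support function of its Newton polytope. It is a convex function of $q\in\R^n$. Since $(PQ)^\tr=P^\tr+Q^\tr$, we may define $(P/Q)^\tr=P^\tr-Q^\tr$. The {\em tropicalization} of a rational map $f=(f_1,\ldots,f_n)$ is $f^\tr=(f_1^\tr,\ldots,f_n^\tr)$. It is continuous, and it is given by an integer matrix on each maximal cone of a finite complete fan. We call these matrices its {\em linear pieces}.

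The degree of a rational function in lowest terms is the larger of the degrees of its numerator and denominator. We have
\[
\max_i\deg f_i\leq\deg f\leq n\max_i\deg f_i,\qquad \deg(u\circ f)\leq\deg u\cdot\deg f.
\]
Every linear piece $E$ of $f^\tr$ satisfies
\begin{equation}\label{eq:lip}
\|E\|\leq2\deg f.
\end{equation}
Thus $f^\tr$ is Lipschitz with constant $2\deg f$.

\begin{lemma}\label{lem:trop}
Let $f$ be admissible and $T=f^\tr$. Then $T$ is a homeomorphism, and
\[
(u\circ f^m)^\tr=u^\tr\circ T^m\qquad(m\in\Z)
\]
for all subtraction-free $u$ in case {\rm(P)}, and for all non-zero rational $u$ in case {\rm(V)}. The linear pieces of $T^m=(f^m)^\tr$ lie in $\GL_n(\Z)$.
\end{lemma}

\begin{proof}
It is enough to prove the formula for $m=1$. Applied to $f$ and $f^{-1}$, it shows that $(f^{-1})^\tr$ is inverse to $T$. Both maps have integer linear pieces, and the remaining claims follow.

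In case (P), the map $u\mapsto u^\tr(q)$ is the semifield homomorphism from subtraction-free functions to $(\R,+,\max)$ which sends $z_i$ to $q_i$; this is \cite[Lemma 2.3]{Cao26}. Hence $u\mapsto(u\circ f)^\tr(q)$ and $u\mapsto u^\tr(T(q))$ are semifield homomorphisms. They agree on the $z_i$, so they are equal.

In case (V) the statement is known (cf.\ \cite{GHK}), and we include a proof. By continuity we may assume that the coordinates of $q$ are linearly independent over $\Q$. Then $u^\tr(q)=\langle{\bf h}(u),q\rangle$ for a unique ${\bf h}(u)\in\Z^n$. Call a rational function {\em small} if it is zero or its tropicalization is negative at $q$. The function $z_j\partial_ju/u-h_j(u)$ is small for every non-zero Laurent polynomial $u$, hence for every non-zero rational $u$. Therefore
\[
\det(z_j\partial_jf_i/f_i)-\det(h_j(f_i))
\]
is small. The first determinant is the non-zero constant $f^*\omega/\omega$, and a small constant is zero. So $\det(h_j(f_i))\neq0$, and the coordinates of $T(q)$ are linearly independent over $\Q$. Distinct Laurent monomials in $f_1,\ldots,f_n$ then have distinct tropical values at $q$. Hence $(P\circ f)^\tr(q)=P^\tr(T(q))$ for every non-zero Laurent polynomial $P$.
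\end{proof}

\begin{lemma}\label{lem:deg}
Suppose that an admissible map $f$ has algebraically independent global functions $u_1,\ldots,u_n$. Then $\frac12\|T^m\|\leq\deg f^m\leq C\|T^m\|$ for all $m\in\Z$.
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:lip}. The Newton polytope of $u_i\circ f^m$ has support function $u_i^\tr\circ T^m$, so all exponents of $u_i\circ f^m$ have norm at most $C\|T^m\|$. Each $z_j$ satisfies an equation $\sum_{l=0}^eR_l(u_1,\ldots,u_n)z_j^l=0$, where the $R_l$ are polynomials and $R_0R_e\neq0$. Compose this equation with $f^m$ and multiply it by a monomial. We obtain an equation for $z_j\circ f^m$ whose coefficients are polynomials of degree at most $C\|T^m\|$. The numerator of $z_j\circ f^m$ divides the constant coefficient, and its denominator divides the leading coefficient.
\end{proof}

\subsection{Limits of sequences and of convex bodies}
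The first lemma is a form of Ekeland's variational principle.

\begin{lemma}\label{lem:times}
Let $(s_m)_{m\geq0}$ be positive numbers with $\limsup s_m^{1/m}=\lambda\in(0,\infty)$. There is a sequence $m_k\to\infty$ such that $s_{m_k}^{1/m_k}\to\lambda$ and
\[
\limsup_{k\to\infty}\,s_{m_k+j}/s_{m_k}\leq\lambda^j\qquad\text{for every }j\in\Z.
\]
\end{lemma}

\begin{proof}
Put $b_m=\log s_m-m\log\lambda$, and fix $0<\varepsilon\leq1/5$. Choose $c>0$ with $b_m\leq\varepsilon^2m+c$ for all $m$. Then choose $M\geq(c+1)/\varepsilon^2$ with $b_M\geq-\varepsilon^2M$. Let $m$ maximize $b_m-\varepsilon|m-M|$. Then $b_{m+j}\leq b_m+\varepsilon|j|$ for all $j\geq-m$. Moreover,
\[
\varepsilon|m-M|\leq b_m-b_M\leq\varepsilon^2(m+2M).
\]
This gives $m\geq M/2$ and $b_m\geq b_M\geq-2\varepsilon^2m$. Now let $\varepsilon$ tend to $0$.
\end{proof}

\begin{lemma}\label{lem:measure}
Let $K_1\supseteq K_2\supseteq\cdots$ be compact convex neighborhoods of $0$ in $\R^n$. Suppose that $K=\bigcap K_m$ spans a subspace $W$ of dimension $d\geq1$. Then a subsequence of the uniform probability measures on the $K_m$ converges weakly to a measure on $K$ which has a density with respect to Lebesgue measure on $W$. This density is positive and continuous on the relative interior $K^\circ$ of $K$.
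\end{lemma}

\begin{proof}
Let $\pi$ be the orthogonal projection onto $W$. The image under $\pi$ of the uniform probability measure on $K_m$ has a density $p_m$ on $\pi(K_m)\supseteq K$, proportional to the volume of the fibers. By Brunn's concavity theorem (see \cite[Section 7.1]{Sch}), $p_m^{1/(n-d)}$ is concave if $d<n$. If $d=n$, then $p_m$ is constant. In both cases $p_m^{1/n}$ is concave.

Shrink $\pi(K_m)$ by the factor $1/2$ toward a point where $p_m$ is maximal. On the resulting set we have $p_m\geq2^{-n}\max p_m$. Hence $\max p_m\leq4^n/\vol_d(K)$. A uniformly bounded sequence of concave functions has a subsequence which converges locally uniformly on $K^\circ$. So we may assume that $p_m\to p$ on $K^\circ$, where $p^{1/n}$ is concave and non-negative.

Since $\vol_d(\pi(K_m)\setminus K)\to0$, the convergence holds in $L^1(W)$ and $\int_Kp=1$. A non-negative concave function on $K^\circ$ which is not identically zero is positive and continuous. Finally, $\max_{q\in K_m}\|q-\pi(q)\|\to0$, so the measures and their projections have the same weak limit.
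\end{proof}

\subsection{Proof of the first main result}

\begin{theorem}\label{thm:general}
Let $f$ be an admissible birational map of $(\C^*)^n$ with enough global functions. Then $\lambda(f)$ is a weak Perron unit of degree at most $\max_d\,d\binom nd$.
\end{theorem}

\begin{proof}
Put $\lambda=\lambda(f)$, $T=f^\tr$ and $S=\lambda^{-1}T$. Let $u_1,\ldots,u_s$ be global functions as in Definition \ref{def:main} (iii). Then
\[
\Omega=\{q\in\R^n\mid u_i^\tr(q)\leq1\text{ for all }i\}
\]
is a compact convex neighborhood of $0$. By Lemma \ref{lem:trop}, the set $T^{-j}(\Omega)$ is defined by the inequalities $(u_i\circ f^j)^\tr\leq1$. Since $u_i\circ f^j$ is a Laurent polynomial, this set is convex. Hence $S^j(\Omega)$ is a compact convex neighborhood of $0$ for every $j\in\Z$. Put
\[
K_m=\bigcap_{|j|\leq m}S^j(\Omega),\qquad K=\bigcap_{j\in\Z}S^j(\Omega).
\]
The set $K$ is compact and convex, and $S(K)=K$.

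We first show that $K\neq\{0\}$. By Lemma \ref{lem:deg}, we can apply Lemma \ref{lem:times} to $s_m=\|T^m\|$. Choose $q_k$ in the unit ball with $\|T^{m_k}(q_k)\|=s_{m_k}$, and let $w$ be a limit point of $T^{m_k}(q_k)/s_{m_k}$. Then $\|w\|=1$, and $\|S^j(w)\|\leq1$ for all $j\in\Z$. So a small positive multiple of $w$ lies in $K$. Let $W$ be the span of $K$, and let $d\geq1$ be its dimension.

Fix $l\geq1$. Consider the maximal cones $\sigma$ of a fan of linearity of $T^l$ for which $\sigma\cap K$ has dimension $d$. The relative interiors of these sets $\sigma\cap K$ have dense union in $K$. The linear piece $E_\sigma$ maps $\sigma\cap K$ into $\lambda K$, so it preserves $W$. The Jacobian of $S^l|_K$ on $\sigma\cap K$ is
\[
J_\sigma=\lambda^{-ld}\,|\det(E_\sigma|_W)|.
\]
We claim that $J_\sigma=1$.

The sets $S^l(K_m)=\bigcap_{|j|\leq m}S^{j+l}(\Omega)$ are convex and decrease to $K$, as do the sets $K_m$. All linear pieces of $T^l$ have determinant $\pm1$ on $\R^n$. So $S^l$ carries the uniform probability measure on $K_m$ to the one on $S^l(K_m)$. Apply Lemma \ref{lem:measure} to the two sequences in turn. Along a common subsequence, we obtain limit measures with densities $p$ and $p'$, and $S^l$ carries the first measure to the second. By invariance of domain, $S^l(K^\circ)=K^\circ$. The change of variables formula gives
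\[
p(q)/p'(S^l(q))=J_\sigma\qquad\text{for $q$ in the relative interior of }\sigma\cap K.
\]
The left side is a continuous function on the connected set $K^\circ$, and it takes finitely many values on a dense subset. Hence all $J_\sigma$ have the same value $J$. Since $\vol_d(K)=\vol_d(S^l(K))=J\vol_d(K)$, we have $J=1$, as claimed.

Thus, for every $l\geq1$, there is a linear piece $E_l\in\GL_n(\Z)$ of $T^l$ such that one of the numbers $\pm\lambda^{ld}$ is an eigenvalue of $\bigwedge^dE_l$. Taking $l=1$, we see that $\lambda$ is an algebraic unit of degree at most $d\binom nd$. If $\lambda'$ is a Galois conjugate of $\lambda$, then one of $\pm(\lambda')^{ld}$ is also an eigenvalue of $\bigwedge^dE_l$. By \eqref{eq:lip}, we get $|\lambda'|^l\leq\rho(E_l)\leq2\deg f^l$. Letting $l\to\infty$ gives $|\lambda'|\leq\lambda$.
\end{proof}

\section{Dynamical degrees of cluster transformations}\label{sec:cluster}

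\subsection{Tropical points and $F$-polynomials}
Let $B$ be a skew-symmetrizable $n\times n$ matrix. Let $D={\rm diag}(d_1,\ldots,d_n)$ be the minimal positive integer diagonal matrix for which $DB$ is skew-symmetric. It is preserved by every mutation loop. A {\em vertex} $t$ is a finite sequence of mutations and permutations applied to the initial vertex $t_0$. It carries a matrix $B_t=(b^t_{ij})$, a coefficient-free cluster ${\bf x}_t$ and a $Y$-cluster ${\bf y}_t$. We follow the conventions of \cite{FZ4}.

A {\em tropical point} is a family $(q^t)$ of vectors in $\R^n$ which are related by the tropicalized $Y$-mutations. That is, if $t'$ is obtained from $t$ by mutation in direction $k$, then
\begin{equation}\label{eq:q}
q_k^{t'}=-q^t_k,\qquad q_j^{t'}=q_j^t+[-b^t_{kj}]_+[q_k^t]_+-[b^t_{kj}]_+[-q_k^t]_+\quad(j\neq k).
\end{equation}

A cluster variable $u=x_{i;s}$ has a $g$-vector $g_u^t\in\Z^n$ and an $F$-polynomial $F_u^t$ with respect to each vertex $t$. For $t=s$ they are $e_i$ and $1$. We use the following facts.
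\begin{itemize}
\item[(F1)] $F_u^t$ is a subtraction-free polynomial with constant term $1$.
\item[(F2)] We have $u={\bf x}_t^{g_u^t}F_u^t(\widehat{\bf y}_t)$, where $\widehat y_{j;t}=\prod_ix_{i;t}^{b_{ij}^t}$. Also $y_{j;s}={\bf y}_t^{{\bf c}}\prod_iF^t_{x_{i;s}}({\bf y}_t)^{b^s_{ij}}$ for some ${\bf c}\in\Z^n$ depending on $j,s,t$.
\item[(F3)] The family $(Dg_u^t)$ is a tropical point.
\item[(F4)] If $t'$ is obtained from $t$ by mutation in direction $k$, and $g=g_u^t$, then
\[
(1+y_{k;t})^{-[-g_k]_+}F_u^t({\bf y}_t)=(1+y_{k;t'})^{-[g_k]_+}F_u^{t'}({\bf y}_{t'}).
\]
\item[(F5)] The polynomials $F^t_{x_{1;s}},\ldots,F^t_{x_{n;s}}$ are pairwise coprime.
\end{itemize}
Fact (F2) is \cite[Corollary 6.3 and Proposition 3.13]{FZ4}. Facts (F1), (F3) and (F4) combine \cite[Proposition 6.8]{FZ4} with Conjectures 5.4, 6.10 and 7.12 of that paper. These conjectures were proved in \cite{DWZ} for skew-symmetric matrices, and they follow from \cite{GHKK,NZ} in general. Fact (F5) holds because the $F$-polynomials of non-initial cluster variables are irreducible and determine these variables \cite{CKQ}.

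We write $F[q]$ for $F^\tr(q)$. Part (iii) of the next lemma is Cao's construction of the $F$-invariant \cite{Cao23}; we recall its short proof.

\begin{lemma}\label{lem:F}
Let $u,v$ be cluster variables, and put $g=g_u^t$.
\begin{itemize}
\item[(i)] $F_u^t[q]\geq[-g_k]_+[q_k]_+$ for all $q\in\R^n$ and all $k$. In particular, $\deg F_u^t\geq[-g_k]_+$.
\item[(ii)] For a tropical point $(q^t)$ and a mutation from $t$ to $t'$ in direction $k$,
\[
F_u^t[q^t]-F_u^{t'}[q^{t'}]=[-g_k]_+[q_k^t]_+-[g_k]_+[-q_k^t]_+.
\]
\item[(iii)] The number $(u\,\|\,v)\coloneqq F_u^t[Dg_v^t]+F_v^t[Dg_u^t]$ does not depend on $t$.
\item[(iv)] $d_k\,g^t_{u,k}\,g^t_{v,k}\geq-(u\,\|\,v)$ for all $t$ and $k$.
\item[(v)] The vector $g$ lies in the Newton polytope of the Laurent expansion of $u$ in ${\bf x}_t$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Set $y_{j;t}=0$ for $j\neq k$ in (F4). Then $y_{j;t'}=0$ for $j\neq k$, and $y_{k;t'}=y_{k;t}^{-1}$. As $y_{k;t}\to\infty$, the right side tends to $1$. Hence the restriction of $F_u^t$ to the $k$th axis has degree $[-g_k]_+$. So the Newton polytope of $F_u^t$ contains $0$ and $[-g_k]_+e_k$.

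(ii) This is the tropicalization of the subtraction-free identity (F4).

(iii) Take $q^t=Dg_v^t$ in (ii). The right side changes sign when $u$ and $v$ are interchanged.

(iv) Apply (i) to both terms of $(u\,\|\,v)$.

(v) By (F2), the support function of this polytope is $q\mapsto\langle g,q\rangle+F_u^t[B_t^Tq]$, which is at least $\langle g,q\rangle$.
\end{proof}

\subsection{Orbits of a mutation loop}
Fix a mutation loop, and put $T=\varphi_Y^\tr$. Both $\varphi_A$ and $\varphi_Y$ satisfy (P). For $m\in\Z$, let $t_m$ be the vertex reached after $m$ repetitions of the loop. The vertices met between $t_m$ and $t_{m+1}$, including these two, are said to have {\em level} $m$. Every tropical point satisfies $q^{t_{m+1}}=T(q^{t_m})$. By (F3) and periodicity,
\begin{equation}\label{eq:g}
Dg^{t_l}_{x_{i;t_m}}=d_i\,T^{l-m}(e_i).
\end{equation}
Put
\[
\kappa_m=\max_i\|T^m(e_i)\|\geq1,\qquad\alpha_\pm=\limsup_{m\to\infty}\kappa_{\pm m}^{1/m}.
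\]
Replacing the loop by its inverse interchanges $\alpha_+$ and $\alpha_-$. Let $\Psi$ be the finite set of functions $q^{t_0}\mapsto q^t_k$, where $t$ has level $0$ and $1\leq k\leq n$. These functions are continuous and positively homogeneous.

\begin{lemma}\label{lem:sign}
For every $j\in\Z$ there is a constant $C_j$ such that
\[
\psi(T^m(e_i))\,\psi(T^{m+j}(e_i))\geq-C_j
\]
for all $\psi\in\Psi$, all $i$ and all $m\in\Z$.
\end{lemma}

\begin{proof}
Put $u=x_{i;t_0}$ and $v=x_{i;t_{-j}}$. By \eqref{eq:g}, the two factors are $d_kg^t_{u,k}/d_i$ and $d_kg^t_{v,k}/d_i$ for some $k$ and some vertex $t$ of level $m$. Since $u$ and $v$ do not depend on $m$, the claim follows from Lemma \ref{lem:F} (iv).
\end{proof}

This inequality takes the place of sign stability.

\begin{proposition}\label{pro:eigen}
If $\alpha_+>1$, then $\alpha_+$ is a tropical eigenvalue. If $\alpha_->1$, then $\alpha_-^{-1}$ is a tropical eigenvalue.
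\end{proposition}

\begin{proof}
By symmetry it suffices to treat $\alpha=\alpha_+$. Choose $i$ such that $s_m=\|T^m(e_i)\|$ satisfies $\limsup s_m^{1/m}=\alpha$, and let $m_k$ be given by Lemma \ref{lem:times}. Then $s_{m_k}\to\infty$. After passing to a subsequence, $T^{m_k}(e_i)/s_{m_k}$ converges to a vector $w$ of norm $1$. The vectors $w_j=T^j(w)$ satisfy $\|w_j\|\leq\alpha^j$ for all $j\in\Z$.

Divide the inequalities of Lemma \ref{lem:sign} by $s_{m_k}^2$ and pass to the limit. We get $\psi(w_j)\psi(w_{j'})\geq0$ for all $j,j'\in\Z$ and $\psi\in\Psi$. So there are signs $\varepsilon_\psi$ such that all $w_j$ lie in
\[
\Sigma=\{q\in\R^n\mid\varepsilon_\psi\psi(q)\geq0\text{ for all }\psi\in\Psi\}.
\]
On each half-space $\pm q_k^t\geq0$, the map \eqref{eq:q} is given by a matrix in $\GL_n(\Z)$. By induction along the loop, $\Sigma$ is a closed convex cone on which $T$ agrees with a matrix $E\in\GL_n(\Z)$. Also $\Sigma$ lies in one closed orthant, because $\Psi$ contains the coordinate functions.

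We have $w_j=E^jw$ for all $j\in\Z$. Hence the operators $(E/\alpha)^j$, $j\in\Z$, are uniformly bounded on the span of the $w_j$. It follows that $\|\alpha^{-j}w_j\|\geq c$ for some $c>0$ and all $j$. The averages $\frac1N\sum_{j=0}^{N-1}\alpha^{-j}w_j$ are bounded and lie in $\Sigma$. Their $\ell^1$-norms are at least $c$, since the summands lie in one orthant. Any limit point $q$ of these averages is therefore non-zero, and $T(q)=Eq=\alpha q$.
\end{proof}

We next compare the degrees with the numbers $\kappa_m$.

\begin{lemma}\label{lem:upper}
For $m\geq0$, both $\deg\varphi_A^m$ and $\deg\varphi_Y^m$ are at most $C\sum_{l=0}^m\kappa_l\kappa_{l-m}$.
\end{lemma}

\begin{proof}
Denote the sum by $N_m$, and note that $\kappa_{\pm m}\leq N_m$. Let $u=x_{i;t_m}$, and let $(q^t)$ be the tropical point with $q^{t_0}=e_j$. At a vertex $t$ of level $l$ we have $\|q^t\|\leq C\kappa_l$, and $\|g_u^t\|\leq C\kappa_{l-m}$ by \eqref{eq:g}. Sum Lemma \ref{lem:F} (ii) over the mutations between $t_0$ and $t_m$. Since $F_u^{t_m}=1$, we obtain
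\[
\deg_{y_j}F_u^{t_0}=F_u^{t_0}[e_j]\leq CN_m.
\]
As $\|g_u^{t_0}\|\leq C\kappa_{-m}$, the first formula in (F2) gives the bound for $\varphi_A^m$. Now tropicalize the second formula in (F2), with $t=t_0$ and $s=t_m$, and evaluate it at $e_1,\ldots,e_n$. This shows that $\|{\bf c}\|\leq\kappa_m+CN_m$, and the bound for $\varphi_Y^m$ follows.
\end{proof}

\begin{lemma}\label{lem:negative}
Let $(q^t)$ be a tropical point, $\mu>1$ and $\varepsilon=\pm1$. Suppose that $[-q_k^t]_+\leq C\mu^m$ for all $k$, all $m\geq0$ and all $t$ of level $\varepsilon m$. Then $\|q^{t_{\varepsilon m}}\|=O(\mu^m)$.
\end{lemma}

\begin{proof}
In \eqref{eq:q} we have $|q_k^t|=[-q_k^t]_++[-q_k^{t'}]_+$ and $\|q^{t'}-q^t\|\leq C|q_k^t|$. Permutations preserve the norm. So the claim follows by summing a geometric series.
\end{proof}

\subsection{Proof of the second main result}
The matrix $B$ has a {\em reddening sequence} if and only if there is a vertex $s$ such that the $g$-vectors of $x_{1;t_0},\ldots,x_{n;t_0}$ with respect to $s$ are $-e_1,\ldots,-e_n$ in some order. The map $L$ of the introduction is the restriction of $\varphi_A^\tr$ to $\ker B^T$.

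\begin{theorem}\label{thm:cluster}
Consider any mutation loop of a skew-symmetrizable $n\times n$ matrix $B$, and put $\lambda=\lambda(\varphi_Y)$.
\begin{itemize}
\item[(i)] $\lambda$ is a weak Perron unit of degree at most $n$. It is the largest of the numbers $1$ and $\mu^{\pm1}$, where $\mu$ runs over the tropical eigenvalues.
\item[(ii)] $\lambda=\lambda(\varphi_Y^{-1})=\max\{\lambda(\varphi_A),\lambda(\varphi_A^{-1})\}=\max\{\alpha_+,\alpha_-\}$.
\item[(iii)] $\lambda(\varphi_A)=\lambda$ in each of the following cases: {\rm(a)} $B$ has a reddening sequence; {\rm(b)} $\rho(L)=\rho(L^{-1})$, which holds if $B$ has corank at most $2$; {\rm(c)} $\varphi_A$ is birationally conjugate to its inverse.
\end{itemize}
\end{theorem}

\begin{proof}
(ii) Put $\alpha=\max\{\alpha_+,\alpha_-\}$. By Lemma \ref{lem:upper}, applied to the loop and to its inverse, the four numbers $\lambda(\varphi_A^{\pm1})$ and $\lambda(\varphi_Y^{\pm1})$ are at most $\alpha$. Lemma \ref{lem:F} (v) and \eqref{eq:g} give $\kappa_{-m}\leq C\deg\varphi_A^m$ for $m\in\Z$. Hence
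\begin{equation}\label{eq:A}
\lambda(\varphi_A)\geq\alpha_-,\qquad\lambda(\varphi_A^{-1})\geq\alpha_+.
\end{equation}
By \eqref{eq:lip}, we have $\lambda\geq\alpha_+$. By symmetry, it only remains to prove $\lambda\geq\alpha_-$.

Fix $\mu>\lambda$ and an index $i$, and put $u=x_{i;t_0}$. If the $i$th row of $B$ is zero, then $\|T^m(e_i)\|=1$ for all $m$ by \eqref{eq:q}. Otherwise choose $j$ with $b_{ij}\neq0$. Let $t$ have level $-m$. The map which expresses ${\bf y}_{t_0}$ in terms of ${\bf y}_t$ is the composition of $\varphi_Y^m$ with one of finitely many birational maps. So $y_{j;t_0}$ has degree at most $C\mu^m$ in the variables ${\bf y}_t$. By (F1), (F2) and (F5), the polynomial $F_u^t$ divides its numerator or its denominator. Lemma \ref{lem:F} (i) now gives $[-g^t_{u,k}]_+\leq C\mu^m$ for all $k$. By Lemma \ref{lem:negative}, we get $\|T^{-m}(e_i)\|=O(\mu^m)$. Thus $\alpha_-\leq\mu$, as required.

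(i) If $\mu$ is a tropical eigenvalue, then $\mu^{\pm m}\leq\|T^{\pm m}\|$. So $\mu^{\pm1}\leq\lambda$ by \eqref{eq:lip} and (ii). If $\lambda=1$, there is nothing more to prove. Let $\lambda>1$. By (ii) and Proposition \ref{pro:eigen}, after inverting the loop if necessary, there is $q\neq0$ with $T(q)=\lambda q$. Let $E_m\in\GL_n(\Z)$ be the linear piece of $T^m$ on a maximal cone containing $q$. Then $E_mq=\lambda^mq$. The case $m=1$ shows that $\lambda$ is a unit of degree at most $n$. For a Galois conjugate $\lambda'$ we have $|\lambda'|^m\leq\rho(E_m)\leq2\deg\varphi_Y^m$, so $|\lambda'|\leq\lambda$.

(iii) Case (c) follows from (ii), since the dynamical degree is invariant under birational conjugation.

In case (a), let $s$ be the vertex described above, and fix $\mu>\lambda(\varphi_A)$. Let $v=x_{i;t_0}$ and $u=x_{k;t}$, where $t$ has level $m\geq0$. The variable $u$ has degree at most $C\mu^m$ in ${\bf x}_{t_0}$. So $\|g_u^{t_0}\|\leq C\mu^m$ by Lemma \ref{lem:F} (v), and $\|g_u^s\|\leq C\mu^m$ by (F3). The vector $Dg_v^s$ has no positive coordinate, so $F_u^s[Dg_v^s]=0$. Since $g_u^t=e_k$, Lemma \ref{lem:F} (iv) gives
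\[
d_k[-g^t_{v,k}]_+\leq(u\,\|\,v)=F_v^s[Dg_u^s]\leq C\mu^m.
\]
By Lemma \ref{lem:negative}, we get $\alpha_+\leq\mu$. Together with \eqref{eq:A}, this proves $\lambda(\varphi_A)\geq\alpha$.

In case (b), put $R=\varphi_A^\tr$ and $\Gamma=\ker B^T\subseteq\R^n$. The tropicalization of a cluster mutation replaces $q_k$ by
\[
-q_k+\max\Big\{\sum_j[b_{jk}]_+q_j,\ \sum_j[-b_{jk}]_+q_j\Big\}.
\]
The two sums agree on $\Gamma$. By the matrix mutation rule, each of the two linear pieces carries the skew-symmetric form $BD^{-1}$ to the form $\mu_k(B)D^{-1}$; this is the linear version of the invariance of the $2$-form of \cite{GSV}. The kernel of $BD^{-1}$ is $\Gamma$. Hence $R(q+\gamma)=R(q)+L\gamma$ for $\gamma\in\Gamma$, and $R$ induces a map $\overline R$ on $\R^n/\Gamma$ whose linear pieces are symplectic.

The inverse of a symplectic matrix is conjugate to its transpose by a fixed matrix. By \eqref{eq:lip}, we therefore have $\|\overline R^{\,-m}\|\leq C\deg\varphi_A^m$. After choosing a complement to $\Gamma$, we can write $R^{-1}(\bar q,\gamma)=(\overline R^{\,-1}(\bar q),\,L^{-1}\gamma+O(\|\bar q\|))$. Iterating, we obtain
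\[
\|R^{-m}\|\leq C\sum_{l=0}^m(1+\|L^{l-m}\|)\deg\varphi_A^l.
\]
By the Laurent phenomenon \cite{FZ1}, Lemma \ref{lem:deg} applies to $\varphi_A$. So $\lambda(\varphi_A^{-1})\leq\max\{\lambda(\varphi_A),\rho(L^{-1})\}$. Since $\rho(L^{-1})=\rho(L)\leq\lambda(\varphi_A)$, the claim follows from (ii). Finally, $\det L=\pm1$, so $\rho(L)=\rho(L^{-1})$ whenever $\dim\Gamma\leq2$.
\end{proof}

\section{Examples and applications}\label{sec:applications}

\subsection{Affine log Calabi--Yau varieties}

\begin{corollary}\label{cor:CY}
Let $X$ be a smooth complex affine variety which contains $(\C^*)^n$ as a dense open subset, and on which $\omega$ extends to a regular form. Then the dynamical degree of every automorphism $f$ of $X$ is a weak Perron unit.
\end{corollary}

\begin{proof}
The logarithmic form $\omega$ has at most a simple pole along every prime divisor of every smooth birational model. The same is then true of $f^*\omega$, which is also regular on $X$. Hence $f^*\omega/\omega$ has no poles on $(\mathbb P^1)^n$ and is constant. So $f$ satisfies (V).

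Let $u_1,\ldots,u_s$ be non-zero generators of the algebra $\C[X]$. They are global functions, and $n$ of them are algebraically independent. Suppose that $0$ is not an interior point of the convex hull of their Newton polytopes. Then there is a primitive vector $q\in\Z^n$ with $u_i^\tr(q)\leq0$ for all $i$. The valuation $u\mapsto-u^\tr(q)$ is the order of vanishing along a toric boundary divisor, along which $\omega$ has a pole. But this valuation is non-negative on $\C[X]$, so it has a center on $X$. This contradicts the regularity of $\omega$ on $X$. Thus Theorem \ref{thm:general} applies.
\end{proof}

\begin{example}
Consider a recurrence $z_{m+n}z_m=P(z_{m+1},\ldots,z_{m+n-1})$, where $P$ is a complex polynomial with non-zero constant term. The corresponding map satisfies (V). Suppose that all $z_m$, $m\in\Z$, are Laurent polynomials in $z_1,\ldots,z_n$; examples arise from Laurent phenomenon algebras \cite{LP,ACH}. We have $z_{m+n}^\tr+z_m^\tr\geq0$. So the only point at which $z_1^\tr,\ldots,z_{2n}^\tr$ are all non-positive is $0$, and there are enough global functions. Hence the dynamical degree is a weak Perron unit.
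\end{example}

\begin{example}
Let $f$ be the monomial automorphism of $(\C^*)^3$ given by a matrix with characteristic polynomial $s^3+s^2-1$. Its dominant eigenvalues are not real, and the set $K$ in the proof of Theorem \ref{thm:general} has dimension $2$. The number $\lambda(f)$ has minimal polynomial $s^6-s^2-1$. So the degree bound in Theorem \ref{thm:general} is attained for $n=3$, and the bound $n$ of Theorem \ref{thm:cluster} does not hold on all positive spaces.
\end{example}

\subsection{Bipartite recurrent quivers}
Let $Q$ be a quiver with skew-symmetric matrix $B$. Suppose that its vertices are divided into even and odd ones, with no arrows between vertices of the same parity. It is {\em recurrent} if mutating at all even vertices takes $B$ to $-B$, and likewise for the odd vertices. Its $T$-system is
\[
X_j(\tau+1)X_j(\tau-1)=\prod_iX_i(\tau)^{[b_{ij}]_+}+\prod_iX_i(\tau)^{[-b_{ij}]_+},
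\]
where $X_j(\tau)$ is defined when $\tau\in\Z$ has the parity of $j$. Two time steps form the transformation $\varphi_A$ of a mutation loop. A {\em weakly subadditive labeling} \cite{GP} is a family of numbers $\nu_i>0$ such that
\[
2\nu_i\geq\max\Big\{\sum_j[b_{ij}]_+\nu_j,\ \sum_j[-b_{ij}]_+\nu_j\Big\}\qquad\text{for all }i.
\]

\begin{corollary}\label{cor:GP}
If a bipartite recurrent quiver has a weakly subadditive labeling, then $\deg\varphi_A^m=O(m^5)$. Moreover, $|\log X_j(\tau)|=O(\tau^6)$ as $\tau\to\infty$ for all positive real initial values. In particular, the $T$-system has zero entropy.
\end{corollary}

\begin{proof}
At time $\tau$ we mutate at the vertices with the parity of $\tau$. Consider the tropical point whose initial value is a standard basis vector. Let $\eta_j(\tau)$ be its $j$th coordinate just before the mutation at $j$ at time $\tau$. By \eqref{eq:q},
\[
\eta_j(\tau+1)+\eta_j(\tau-1)=\sum_i\Big([-\varepsilon b_{ij}]_+[\eta_i(\tau)]_+-[\varepsilon b_{ij}]_+[-\eta_i(\tau)]_+\Big),\qquad\varepsilon=(-1)^\tau.
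\]
Put $M(\tau)=\sum_i\nu_i|\eta_i(\tau)|$, where $i$ has the parity of $\tau$. The labeling condition gives
\[
\sum_j\nu_j\,|\eta_j(\tau+1)+\eta_j(\tau-1)|\leq2M(\tau).
\]
By Lemma \ref{lem:sign}, we have $\eta_j(\tau+1)\eta_j(\tau-1)\geq-C_1$. So if these two numbers have opposite signs, one of them has absolute value at most $\sqrt{C_1}$. In all cases,
\[
|\eta_j(\tau+1)|+|\eta_j(\tau-1)|\leq|\eta_j(\tau+1)+\eta_j(\tau-1)|+2\sqrt{C_1}.
\]
Hence $M(\tau+1)-2M(\tau)+M(\tau-1)\leq C$ for all $\tau\in\Z$, and $M(\tau)=O(\tau^2)$. It follows that $\kappa_{\pm m}=O(m^2)$. Lemma \ref{lem:upper} now gives $\deg\varphi_A^m=O(m^5)$.

For the second claim, put $R=\varphi_A^\tr$ and $G(q)=\log\varphi_A(e^q)$, where $\log$ and $\exp$ act on each coordinate. Since $\varphi_A$ is subtraction-free, $G-R$ is bounded on $\R^n$. By \eqref{eq:lip},
\[
\|G^m(q)-R^m(q)\|\leq\sum_{l=0}^{m-1}\|R^lG^{m-l}(q)-R^{l+1}G^{m-l-1}(q)\|\leq C\sum_{l=0}^{m-1}\deg\varphi_A^l=O(m^6).
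\]
As $\|R^m(q)\|=O(m^5)$, the claim follows.
\end{proof}

\subsection{Cluster recurrences of period one}
Let $n\geq2$, and keep the notation of Corollary \ref{intro-FH}. Fordy and Marsh \cite{FM} showed that there is a skew-symmetric matrix $B$ with first row $(0,a_1,\ldots,a_{n-1})$ for which mutation at $1$, followed by the cyclic shift of the indices, is a mutation loop. Its transformation is
\[
\varphi_A(z_1,\ldots,z_n)=(z_2,\ldots,z_{n+1}),
\]
with $z_{n+1}$ given by \eqref{eq:FM}. Let $\delta_m=z_m^\tr(-e_1)$ be the exponent of $z_1$ in the denominator of $z_m$. This sequence solves the tropicalization of \eqref{eq:FM} with initial values $(-1,0,\ldots,0)$. Fordy and Hone \cite[Section 3]{FH} conjectured that its growth gives the entropy.

\begin{corollary}\label{cor:FH}
For the recurrence \eqref{eq:FM},
\[
\lambda(\varphi_A)=\limsup_{m\to\infty}|\delta_m|^{1/m}=\max\{|s|\mid s\in\C,\ P_+(s)P_-(s)=0\}.
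\]
The entropy is zero if and only if $\sum_j[a_j]_+\leq2$ and $\sum_j[-a_j]_+\leq2$.
\end{corollary}

\begin{proof}
Reversing the order of the coordinates conjugates $\varphi_A$ to its inverse. So $\lambda(\varphi_A)=\lambda(\varphi_Y)=\lambda$ by Theorem \ref{thm:cluster} (iii).

By \eqref{eq:q}, on the half-space $\pm q_1\leq0$ the map $T$ is the linear map
\[
E_\pm(q)=(q_2+[\pm a_1]_+q_1,\ \ldots,\ q_n+[\pm a_{n-1}]_+q_1,\ -q_1).
\]
Its characteristic polynomial is $P_\pm$, and all its eigenvectors have $q_1\neq0$. Hence the tropical eigenvalues are exactly the positive roots of $P_+P_-$. This polynomial is palindromic, so Theorem \ref{thm:cluster} (i) shows that $\lambda$ is at most the largest modulus of a root.

Conversely, suppose that $P_\pm$ has a positive root. The orbit of a corresponding eigenvector lies in the open half-space $\pm q_1<0$. So $E_\pm^m$ is a linear piece of $T^m$, and $\rho(E_\pm)\leq\lambda$ by \eqref{eq:lip}. If $P_\pm$ has no positive root, then $P_\pm(1)>0$. In that case $P_\pm$ is $s^n+1$ or $s^n-s^{n/2}+1$, and its roots have modulus $1$. This proves the formula for $\lambda$ in terms of roots.

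If $\sum_j[\pm a_j]_+=2$, then $P_\pm=(s^j-1)(s^{n-j}-1)$ for some $j$. If the sum is at least $3$, then $P_\pm(1)<0$, and there is a real root greater than $1$. This proves the criterion for zero entropy.

Finally, put $\delta=\limsup|\delta_m|^{1/m}$. Clearly $\delta\leq\lambda$. The tropical recurrence is invertible, so the integers $\delta_m$ are not eventually zero, and $\delta\geq1$. We have $\varphi_A^\tr(-e_j)=-e_{j-1}$ for $j\geq2$. So the exponent of $z_j$ in the denominator of $z_m$ is $\delta_{m-j+1}$. Lemma \ref{lem:F} (v) then gives
\[
[-g^{t_0}_{z_m,j}]_+\leq|\delta_{m-j+1}|.
\]
Every vertex of the loop is a relabeling of $t_0$ or $t_1$. Hence \eqref{eq:g} and Lemma \ref{lem:negative} give $\alpha_-\leq\delta$. The inverse loop has the same denominators in reverse order, so $\alpha_+\leq\delta$ as well. Thus $\lambda\leq\delta$ by Theorem \ref{thm:cluster} (ii).
\end{proof}

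\end{document}
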